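\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}

\title[Normal Forms for Surface Singularities]{Polynomial Normal Forms for Surface Singularities with Non-Degenerate Newton Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

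\begin{abstract}
The normal form theorem of B\"ohm, Marais and Pfister concerns germs in two variables with non-degenerate Newton boundary. We prove a normal form theorem in three variables. Let $K$ be a $\mu$-constant stratum which contains a germ with non-degenerate Newton boundary. We show that $K$ is smooth, irreducible and unirational, and that a single polynomial family, with as many parameters as the modality, meets every right-equivalence class of $K$ in a non-empty finite set. The shape of the Newton polyhedron is arbitrary, and the other germs of $K$ may be degenerate.
\end{abstract}

\maketitle

\section{Introduction}

Arnold's classification \cite{A} presents $\mu$-constant strata of small modality by polynomial normal forms, that is, by polynomial families which meet each right-equivalence class of the stratum at least once and only finitely often. It is not clear a priori which other strata can be presented in this way. B\"ohm, Marais and Pfister \cite{BMP1,BMP2} have treated the germs of corank $\le 2$ with non-degenerate Newton boundary. They start from the fact, proved with Puiseux expansions, that all germs of such a stratum can be given the same non-degenerate Newton boundary.

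In three variables this starting point is lost. Altmann \cite{Alt} found $\mu$-constant deformations of non-degenerate germs which need terms below the Newton boundary, and Luengo \cite{Lu} showed that strata of surface singularities can be singular. The simultaneous embedded resolution in \cite{LMS} assumes that the whole deformation is non-degenerate. The recent preprint \cite{OA} uses the minimal model program to prove topological triviality of $\mu$-constant families of surfaces, which does not describe the stratum as a variety. Our result is the following.

\begin{theorem}\label{main}
Let $f\in\m^2\subset\C\{x_1,x_2,x_3\}$ be a convenient germ with non-degenerate Newton boundary. Then the whole $\mu$-constant stratum of $f$ is smooth, irreducible and unirational. It has a polynomial normal form whose number of parameters is the modality of $f$.
\end{theorem}

The germs $f(x_1,x_2)+x_3^2$ give the setting of \cite{BMP1}, up to stable equivalence. Theorem \ref{main} is an existence theorem: we do not claim linear dependence on the parameters (see Remark \ref{linear}). We do not decide the case of four or more variables.

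The proof replaces the Newton boundary by a minimal log resolution of the ambient space. Several of its tools are borrowed. The estimate which makes this resolution persist in families rests on the Higgs sheaves of Viehweg and Zuo \cite{VZ} and on a maximum principle of the kind used in \cite{TY,De}. Killing obstructions by Bogomolov--Sommese vanishing is familiar from surfaces \cite{HP}, and the description of toric deformations by connected components follows \cite{Il}. A theorem of Banecki \cite{Ba} takes us from the general germ of the stratum to every germ.

Section \ref{prelim} fixes the terminology. In Section \ref{nf} we derive the normal form from a structure theorem for the stratum, whose proof occupies the remaining sections. Section \ref{fam} shows that minimal resolutions persist in $\mu$-constant families, Section \ref{smooth} deduces that the stratum is smooth, and Section \ref{rat} parametrizes it.

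\section{Definitions and Preliminary Results}\label{prelim}

We write $x=(x_1,x_2,x_3)$ and $\m=\langle x\rangle$. Non-degeneracy is meant in the sense of Kouchnirenko \cite{Kou}. For singularities of pairs (lc, slc, klt, plt, dlt) we follow \cite{Ko}.

\begin{defn}
Let $\mu=\mu(f)$ and $\nu\ge\mu+1$. The \textbf{$\mu$-constant stratum} $K$ of $f$ is the connected component, containing the $\nu$-jet of $f$, of the reduced locus in $\m^2/\m^{\nu+1}$ with Milnor number $\mu$. A \textbf{polynomial normal form} for $K$ is a polynomial map $\Phi:\C^m\to\C[x]$ such that the preimage of each right-equivalence class of $K$ is finite and non-empty, and such that $\Phi$ takes values in $K$ outside a proper hypersurface.
\end{defn}

\begin{remark}\label{det}
If $F\in R[[x]]$ is a $\mu$-constant family over a reduced ring, then $R[[x]]/\Jac(F)$ is locally free of rank $\mu$, so $\m^\mu\subset\Jac(F)$. Adding terms in $\m^{\mu+2}$ therefore amounts to a formal change of coordinates over $R$. In particular, increasing $\nu$ only multiplies $K$ by an affine space. All orbits in $K$ have codimension $\mu-1$ in $\m^2/\m^{\nu+1}$, so they are closed in $K$. Their codimension in $K$ is the modality \cite{Ga}. If $f$ is simple, $K$ is a single orbit and Theorem \ref{main} is clear. We exclude this case from now on.
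\end{remark}

\begin{defn}
A \textbf{model} of a germ $g$ is a normal projective modification $\pi:Y\to(\A^3,0)$, isomorphic outside $0$, such that $(Y,\Delta)$ is lc and $K_Y+\Delta$ is nef. Here $\Delta=E+X$, where $E=\sum E_i$ is the reduced exceptional divisor and $X$ is the strict transform of $\{g=0\}$. Models $\cY\to\A^3\times T$ of a family over a smooth curve $T$ are defined in the same way, along $0\times T$.

A model $Y$ is \textbf{good} if it has quotient singularities and $\Delta$ has simple normal crossings on the smooth charts which are \'etale in codimension one over $Y$. We then regard $Y$ as an orbifold. A \textbf{family of good models} is an orbifold, smooth over the base and with relative simple normal crossings, whose fibers are good models.
\end{defn}

All models are crepant over the lc modification $Y^c$, on which $K_{Y^c}+\Delta$ is ample \cite{OX}. So they have the same lc places. Each is dominated by a $\mathbb Q$-factorial dlt model \cite[1.34]{Ko}. Since $(Y,\Delta-\epsilon\dv g)$ is klt, small $\mathbb Q$-factorializations exist, and we can run a minimal model program (MMP) over $Y^c$ for any divisor \cite{BCHM}. We write $N=\sum n_iE_i$ for an exceptional divisor with $-N$ ample; then all $n_i>0$.

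Near a point $p$ of a $\mathbb Q$-factorial model, let $\tilde U$ be the simultaneous index-one cover of the exceptional components. The canonical divisor and $X$ are linearly equivalent to exceptional divisors, so they are Cartier on $\tilde U$ too.

\begin{lemma}\label{local}
\begin{enumerate}
\item Let $p$ lie on exactly $j$ components of $\Delta$, with equations $s_1,\dots,s_j$ on $\tilde U$. For a family, suppose that $t(p)=0$ and that $(\cY,\Delta+\dv t)$ is lc. Then the zero scheme $Z_p$ of the $s_i$ (and $t$) is Gorenstein and slc of dimension $3-j$. If it is smooth, $\tilde U$ is smooth (over $T$) with (relative) simple normal crossings. This always holds for $j=3$. For $j=2$ the only alternative is a node, and then $p$ is an lc center.
\item For a good model, a connected normal local cover which is \'etale in codimension one and makes all $E_i$ Cartier is the smooth chart.
\end{enumerate}
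\end{lemma}

\begin{proof}
(1) The cover is klt, hence Cohen--Macaulay. Apply adjunction repeatedly.

(2) The cover is $\C^3/H$, where $H$ has no reflections and fixes the equations of the $E_i$. A non-trivial element of $H$ would have fixed points outside $E$. But $Y\setminus E$ is smooth.
\end{proof}

\begin{prop}\label{toric}
The germ $f$ of Theorem \ref{main} has a good toric model on which $X$ is nef and $(K_Y+E)\cdot C\le0$ for every component $C$ of $X\cap E$.
\end{prop}

\begin{proof}
By non-degeneracy there is a smooth projective toric log resolution, isomorphic outside $0$, on which $X$ contains no compact invariant curve. Run the $(K_Y+\Delta)$-MMP over $\A^3$. All its steps are toric, and the result $Y$ is a $\mathbb Q$-factorial dlt model. We have $E\neq\emptyset$ because $f$ is not simple. At points on two components of $\Delta$, the model is good by Lemma \ref{local}. At the other points of $E$, it is good because it is simplicial.

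The MMP is an isomorphism at the generic points of the lc centers of $Y$. Hence $X$ still contains no compact invariant curve, so it is nef. Moreover, $-(K_Y+E)$ is equivalent to the strict transform of $\{x_1x_2x_3=0\}$, which contains no component of $X\cap E$.
\end{proof}

\section{Normal Forms for Surface Singularities with a non-degenerate Newton Boundary}\label{nf}

A variety is \textbf{retract rational} if the identity of some dense open subset factors through an open subset of an affine space. By Banecki's theorem \cite{Ba}, every point of a smooth retract rational variety has a neighborhood with this property. The following statement will be proved in Sections \ref{smooth} and \ref{rat}.

\begin{theorem}\label{structure}
The stratum $K$ of $f$ is smooth, hence irreducible. It has a finite \'etale cover $\tilde K\to K$ which is retract rational.
\end{theorem}

\begin{lemma}\label{cover}
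There are a principal open set $\Omega=\{q\ne0\}\subset\A^n$ and a smooth surjective morphism $\Psi:\Omega\to K$.
\end{lemma}

\begin{proof}
By \cite{Ba} there are finitely many smooth morphisms from open subsets $U_j$ of affine spaces to $\tilde K$ whose images cover $\tilde K$. Let $r_j:U_j\to K$ be the induced maps. The covering $\tilde K\to K$ factors rationally through a map $r:\A^l\dashrightarrow K$. So $r_j=r\circ\iota_j$ with rational maps $\iota_j$.

Choose non-zero polynomials $q_j$ such that, where $q_j\ne0$, the map $\iota_j$ is regular and avoids the zeros of a common denominator of $r$. With separate variables $z_j$ and $\tau_j$, put
\[
\iota=\frac{\sum_j\tau_j\,q_j(z_j)^{-M}\,\iota_j(z_j)}{\sum_j\tau_j\,q_j(z_j)^{-M}}.
\]
Consider a point with $\tau=(1,0,\dots,0)$, $z_1\in U_1$, and $q_j(z_j)\ne0$ for $j>1$. There $\iota-\iota_1$, and hence $r\circ\iota-r_1$, has entries in $q_1^{M-M_0}\langle\tau_2,\tau_3,\dots\rangle$, where $M_0$ does not depend on $M$. For large $M$, the map $r\circ\iota$ is therefore regular at this point and restricts to $r_1$. The same holds for every $j$.

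So the open set on which $r\circ\iota$ is a smooth morphism to $K$ maps onto $K$. If its complement is defined by $p_1,\dots,p_s$, add variables $\beta_i$ and take $q=\sum\beta_ip_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only the normal form remains to be constructed. Let $m\ge1$ be the modality. For $g\in K$, the preimage $\Lambda_g\subset\Omega$ of the orbit of $g$ is closed, non-empty and of pure dimension $n-m$. We show that, if $n>m$, we can lower $n$ by one and keep this property.

We may assume that on each component $\Lambda$ of each $\Lambda_g$ one of $z_1,\dots,z_{n-1}$ is non-constant. This is automatic for $n-m\ge2$. For $n-m=1$ the curves $\Lambda$ have bounded degree, and a substitution $z_1\mapsto z_1+z_n^b$ with large $b$ achieves it.

Consider the polynomials $p(z_1,\dots,z_{n-1})$ of degree $\le e$, where $e>\dim K$. Their restrictions to $\Lambda$ span a space of dimension $>e$. The units of $\cO(\Lambda)$ form a countable group modulo constants. So the $p$ for which $z_n-p$ is zero or a unit on $\Lambda$ lie in countably many affine subspaces of codimension $\ge e$. For all other $p$, the graph $z_n=p$ cuts $\Lambda$ in a non-empty set of pure codimension one.

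The pairs $(g,p)$ for which the graph misses $\Lambda_g$ or contains a component of it form a constructible set. Its fibers over $K$ have codimension $>\dim K$. Hence a general $p$ works for all $g$, and we replace $\A^n$ by its graph.

When $n=m$, put $\Phi(z)(x)=\Psi(z)\big(q(z)^Mx\big)$. For large $M$ this is polynomial in $z$, and it is right-equivalent to $\Psi(z)$ whenever $q(z)\neq0$.
\end{proof}

\begin{remark}\label{linear}
We do not use the linear family of \cite{BMP1}, which as stated there need not cover the stratum. For $f=x^3+y^9$ it is $f+axy^6+bxy^7$. Its branches are $x=u_iy^3+\cdots$, where the $u_i$ are the roots of $u^3+au+1$. The triple $\{u_i\}$ is an analytic invariant up to affine maps, and none of these roots is the mean of the other two. So the class of $x^3+xy^6$ is missed.
\end{remark}

\section{Good Models in $\mu$-constant Families}\label{fam}

Let $F(x,t)$ be the family given by a morphism from a smooth curve $T$ to $K$, and let $t$ be a local parameter at $0\in T$. We shrink $T$ around $0$ freely. Non-degeneracy plays no role in this section.

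\begin{prop}\label{persist}
After a finite base change, the following hold.
\begin{enumerate}
\item Every good model of $F_0$ is the fiber of a family of good models.
\item Every family of good models over $T\setminus0$ extends to one over $T$.
\end{enumerate}
\end{prop}

The proof rests on an estimate for pluricanonical forms.

\begin{lemma}\label{schwarz}
Let $S_t$ be a smooth projective algebraic family of surfaces, defined near $|t|\le1$. Let $\sigma$ be a relative $a$-canonical form and $I(t)=\int_{S_t}|\sigma|^{2/a}$. Then, for $0<\delta\le1/4$,
\[
(1-15\delta^2)\sup_{|t|\le1}I\le\sup_{\delta\le|t|\le1}I .
\]
\end{lemma}

\begin{proof}
Let $p:Z\to S$ resolve a cyclic cover on which $\omega_0=\sigma^{1/a}$ is defined. The fibers $Z_t$ are smooth outside the zeros of a polynomial $P(t)$. Let $\theta$ be the Higgs field of $H^2(Z_t)$ in the direction $\partial_t$, and put $\omega_k=\theta^k\omega_0\in H^k(Z_t,\Omega^{2-k})$. These classes are primitive for every flat K\"ahler class. So their squared Hodge norms $h_k$ do not depend on that class. Moreover, $h_0$ is a constant multiple of $I$, and $h_3=0$.

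We first show that the $h_k$ are bounded. As in \cite{VZ}, multiplication by $\omega_0$ gives maps $p^*(\Omega^j_S\otimes\omega_{S/T}^{-1})\to\Omega^j_Z$ which respect the filtration by $dt$. Thus $\omega_k$ is, up to a constant, the image of the $k$-th power of the Kodaira--Spencer class of $S$. That class has Dolbeault representatives which are smooth over the whole disc. Let $\eta$ and $\eta'$ be K\"ahler forms on $S$ and $Z$. The resulting representative of $\omega_k$ is pointwise bounded with respect to $p^*\eta+\epsilon\eta'$, uniformly in $t$ and $\epsilon$. Its $L^2$-norm bounds the Hodge norm, and letting $\epsilon\to0$ gives the claim.

Griffiths' curvature formula and the inequality $\|\theta^*\omega_k\|\,\|\omega_{k-1}\|\ge h_k$ give, where $P\neq0$,
\[
\partial_t\partial_{\bar t}\,h_0\ge-h_1,\qquad
\partial_t\partial_{\bar t}\log h_k\ge\frac{h_k}{h_{k-1}}-\frac{h_{k+1}}{h_k}\quad(k=1,2,\ h_k\ne0).
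\]
Put $\rho=1-|t|^2$, so that $\partial_t\partial_{\bar t}\log\rho=-\rho^{-2}$. Consider the largest value taken on the disc by the three functions
\[
|P|^\epsilon h_0,\qquad \tfrac18|P|^\epsilon\rho^2h_1,\qquad\tfrac1{40}|P|^\epsilon\rho^4h_2 .
\]
If the second function attains it, then applying $\rho^2\partial_t\partial_{\bar t}\log$ at that point gives $0\ge8-5-2$. If the third attains it, we get $0\ge5-4$. So the first attains it. Letting $\epsilon\to0$, we find $h_1\le8\rho^{-2}H$ with $H=\sup h_0$.

Hence the continuous function $h_0+15H|t|^2$ is subharmonic for $|t|<1/2$. Apply the maximum principle on $|t|\le\delta$.
\end{proof}

By Remark \ref{det}, we may truncate $F$ in degree $\mu+1$ and add a general form of degree $\mu+4$. By Bertini's theorem and $\mu$-constancy, the projective closures $S_{c,t}$ of $\{F_t=c\}$ are then smooth for small $t$ and small $c\ne0$. Their canonical bundle is $\cO(\mu)$.

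On a model $\cY$, a section of $a(K_\cY+\Delta)$ has the form $\sigma=h\,(dx\wedge dt/F)^a$. All $h\in\Jac(F)^a\supset\m^{a\mu}$ give sections, since the forms $d\log F\wedge dx_i\wedge dx_j\wedge dt$ are logarithmic. We can therefore assume $\deg_xh\le a\mu$ without changing the values of $\sigma$ over $x=0$. Then $h\,(dx/dF)^a$ is an $a$-canonical form on $S_{c,t}$. We put
\[
I(c,t)=\int_{S_{c,t}}|h|^{2/a}|dx/dF|^2,\qquad \ell=\big|\log|c|\big| .
\]
For fixed $c$, Lemma \ref{schwarz} applies to $I(c,\cdot)$ on every small disc $|t|\le r$.

In a normal crossing chart where $\sigma$ has logarithmic poles along exactly $j+1$ coordinate planes, polar coordinates show that the integral is $O(\ell^j)$. It has exact order $\ell^j$ if the residue of $\sigma$ along their intersection is non-zero.

\begin{lemma}\label{lc}
For every model $\cY$, the pair $(\cY,\Delta+\dv t)$ is lc, and the fiber $Y_0$ is a model of $F_0$.
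\end{lemma}

\begin{proof}
Over $T\setminus0$ there is a simultaneous log resolution. So $I=O(\ell^2)$ uniformly on an annulus and, by Lemma \ref{schwarz}, on the whole disc. By Fubini's theorem, $|\sigma|^{2/a}|F|^{2\epsilon}|t|^{2\epsilon-2}$ is locally integrable for all $\epsilon>0$. For suitable $a$ the sections $\sigma$ generate $a(K_\cY+\Delta)$. Hence $(\cY,\Delta-\epsilon\dv F+(1-\epsilon)\dv t)$ is klt, which gives the first claim.

In particular, no exceptional divisor lies over $t=0$. The pair $(\cY,\Delta-\epsilon\dv F+Y_0)$ is plt, so $Y_0$ is normal. The rest is adjunction.
\end{proof}

For a $\mathbb Q$-factorial model $\cY$, let $U$ be the open set where $\tilde U$ is smooth over $T$ with relative simple normal crossings. Call a fiber $Y_t$ \textbf{tame} if its double curves, that is, the intersections of two components of $\Delta_t$, lie in $U$, and $(Y_t,\Delta_t)$ is plt away from them.

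\begin{lemma}\label{tame}
If the general fiber is tame, so is $Y_0$.
\end{lemma}

\begin{proof}
The triple points lie in $U$ by Lemma \ref{local}. Let $W\to Y_0$ be a dlt modification.

\emph{Step 1: no zero-dimensional stratum of $W$ lies over a point $p\notin U$.} Choose $\sigma$ with $\sigma(p)\ne0$. Let $\chi$ be a cutoff function supported in $U$ and equal to $1$ near the triple points. Split $I=I_\chi+I_{1-\chi}$ accordingly.

In the charts of $U$ one sees that, as $c\to0$, the function $I_\chi/\ell^2$ converges uniformly to a continuous function $b(t)$. By tameness, $I_{1-\chi}/\ell^2\to0$ locally uniformly for $t\ne0$. Lemma \ref{schwarz}, with $r$ and $\delta$ arbitrarily small, gives $\limsup I(c,0)/\ell^2\le b(0)$. Hence $I_{1-\chi}(c,0)=o(\ell^2)$, which excludes the stratum.

By adjunction, a node in Lemma \ref{local}(1) would produce such a stratum. So all double curves lie in $U$.

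\emph{Step 2: $(Y_0,\Delta_0)$ is plt at every $p\notin U$.} Otherwise, since the non-klt locus is connected over $p$, some one-dimensional stratum $\Gamma$ of $W$ has $p$ in its image. This image is an lc center of dimension $\le1$. It is disjoint from $U$, because otherwise it would lie in a double curve. By Step 1, $\Gamma$ contains no zero-dimensional stratum.

Now apply \cite[Theorem 4.40]{Ko} to $W\to Y_0^c$: the lc centers which are minimal among those meeting a given fiber all have the same dimension. Therefore no triple point has the same image as $p$ in $\cY^c$. For large $a$, we can thus choose $\sigma$ with $\sigma(p)\neq0$ which vanishes at the triple points of all fibers.

Take $\chi$ equal to $1$ near all double curves. Now $I_\chi/\ell$ converges uniformly to a continuous function, and $I_{1-\chi}$ is locally bounded for $t\ne0$. As in Step 1 we get $I_{1-\chi}(c,0)=o(\ell)$. This contradicts the existence of $\Gamma$.
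\end{proof}

\begin{proof}[Proof of Proposition \ref{persist}]
The lc places of the geometric generic fiber are the monomial valuations at the strata of a dlt model. So after a finite base change they are all defined over $\C(T)$. On a $\mathbb Q$-factorial dlt model, the general fiber is tame by Lemma \ref{local}, and hence so is $Y_0$. The special fiber of each exceptional divisor is then normal and connected, hence irreducible. Every model is dominated by a dlt model, so irreducibility holds on all models. Consequently:
\begin{itemize}
\item[$(\dagger)$] On special fibers, a morphism of models contracts a divisor only if it is the fiber of a contracted divisor.
\end{itemize}
Suppose we are given exceptional divisors $\cE_i$ on a $\mathbb Q$-factorial model and numbers $n_i>0$. Run the MMP for $-\sum n_i\cE_i$ over $\cY^c$. Let $\cY''$ be the ample model and $\cY'\to\cY''$ a small $\mathbb Q$-factorialization.

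(1) Let $Y$ be a good model of $F_0$. By tameness, each $E_i\subset Y$ is a divisor on the special fiber of the dlt model, or a monomial valuation at a stratum in $U$. The corresponding weighted blow-ups of the family yield divisors $\cE_i$ with fibers $E_i$. Apply the construction above, with the coefficients of $N$.

By $(\dagger)$, the induced map of special fibers extracts no divisor. So $Y_0''$ is the ample model of $-N$ over $Y^c_0$, which is $Y$. By $(\dagger)$ again, $Y'_0\to Y$ is small, hence an isomorphism. The special fiber of $\tilde U$ is normal, being the boundary of a plt pair, and it is \'etale in codimension one over $Y$. By Lemma \ref{local}(2) it is the smooth chart. Thus $Y'_0\subset U$.

(2) Apply the construction to an anti-ample exceptional divisor of the given family. Then $\cY'$ extends the family, and $Y'_0$ is tame by Lemma \ref{tame}.

Suppose that $p\in Y'_0\setminus U$. Then $p$ lies on a single component $\{s=0\}$ of $\Delta$, and we may assume that $F$ is a power of $s$ on $\tilde U$. The central fiber of the flat map $(s,t):\tilde U\to\C^2$ is singular, Gorenstein and klt, so it is a Du Val singularity. The discriminant in its versal deformation is a hypersurface. Hence the singular fibers of $(s,t)$ lie over a set of positive dimension. But the fibers with $s\ne0$ are \'etale over the smooth surfaces $S_{c,t}$, and those with $s=0$, $t\neq0$ are smooth by assumption. This is a contradiction.
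\end{proof}

\section{Smoothness of the $\mu$-constant Stratum}\label{smooth}

For a good model, let $V_i$ be the surface underlying the orbifold $E_i$. Let $B_i\subset V_i$ be the reduced union of the double curves of $E$ and the curves of singular points of $Y$. Then
\begin{equation}\label{adj}
-(K_Y+E)|_{E_i}=-(K_{V_i}+B_i)+\text{an effective divisor}.
\end{equation}

\begin{lemma}\label{type}
Every $g\in K$ has a good model such that
\begin{enumerate}
\item $(K_Y+E)\cdot C\le0$ for all components $C$ of $X\cap E$, and
\item for each $i$, either $\kappa(K_{V_i}+B_i)=-\infty$ or the reflexive sheaf $\Omega^{[1]}_{V_i}(\log B_i)$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
The model of Proposition \ref{toric} satisfies (1). It satisfies (2) because $B_i$ is part of the toric boundary. We can join $f$ to $g$ by a chain of curves. So, by Proposition \ref{persist}, it suffices to see that both properties are constant in families of good models.

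This is clear for (1). For (2), resolve the pairs $(V_i,B_i)$ simultaneously. The first alternative persists by the invariance of log plurigenera in log smooth families \cite[Theorem 4.2]{HMX}. In the second, $V_i\setminus B_i$ is diffeomorphic to $(\C^*)^2$. By Deligne's theory, its $H^1$ is spanned in every fiber by two logarithmic forms with non-zero product. As $K_{V_i}+B_i\equiv0$, this product has no zeros.
\end{proof}

\begin{prop}\label{vanish}
For such a model, $H^2(Y,\Theta_Y(-\log\Delta))=0$ and $H^1_E(Y,\Theta_Y(-\log\Delta))=0$.
\end{prop}

\begin{proof}
Let $\mathcal G$ be a vector bundle. A non-zero element of $H^1_E(\mathcal G)=H^0(\mathcal G(*E)/\mathcal G)$ has a pole divisor $Z=\sum z_iE_i>0$. Its leading term is a non-zero section of $\mathcal G(Z)|_{E_i}$ for each $E_i\subset Z$.

Take $\mathcal G=\Theta_Y(-\log\Delta)$, and choose $i$ with $z_i/n_i$ maximal. Then $-Z|_{E_i}$ is big, and it maps non-trivially to $\cO_{E_i}$ or to the logarithmic tangent bundle of the orbifold $E_i$. The first is absurd. The second contradicts \cite[Theorem 2.1]{CP}, by which an lc pair with pseudo-effective log canonical class has generically semipositive orbifold cotangent sheaf. This proves the second assertion.

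For the first, it suffices to show that $H^2(Y,\Theta_Y(-\log E))$ and $H^1(X,\cO_X(X))$ vanish. By duality, the former is dual to $H^1_E(\Omega^1_Y(\log E)\otimes\omega_Y)$. Given a pole divisor $Z$, choose $E_i\subset Z$ as follows.
\begin{itemize}
\item If $Z$ is not reduced, let $(z_i-1)/n_i$ be maximal. Then $(E-Z)|_{E_i}$ is big.
\item If $Z$ is reduced and $Z\ne E$, let $E_i$ meet $E-Z$.
\item If $Z=E$, let $(K_Y+E)|_{E_i}\not\equiv0$. This is possible because $K_Y+E$ is equivalent to a non-zero effective exceptional divisor.
\end{itemize}
By \eqref{adj}, we have $M:=-(K_Y+Z)|_{E_i}\equiv-(K_{V_i}+B_i)+Q$ with $Q$ effective. Moreover $Q\ne0$ if $K_{V_i}+B_i\equiv0$. By Lemma \ref{type}(2), $-M$ is not effective. So the leading term has no residue along $E_i$. It defines a saturated rank one subsheaf of $\Omega^{[1]}_{V_i}(\log B_i)$ whose class is $M$ plus an effective divisor.

This is impossible if $\Omega^{[1]}_{V_i}(\log B_i)$ is trivial. Otherwise the MMP for $(V_i,B_i)$ ends with a Mori fiber space. If its base is a curve, the subsheaf has positive degree on a general fiber, where $\Omega^{[1]}_{V_i}(\log B_i)$ is an extension of line bundles of degree $\le0$. If its base is a point, the subsheaf becomes ample. This contradicts Bogomolov--Sommese vanishing for lc pairs \cite[Theorem 7.2]{GKKP}.

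Finally, $H^1(X,\cO_X(X))$ is dual to $H^1_{X\cap E}(\omega_Y|_X)$. A pole divisor $Z$ on $X$ satisfies $(K_Y+Z)\cdot C\ge0$ for all curves $C\subset Z$. The same three choices, made on $X$ and combined with Lemma \ref{type}(1), give a curve $C\subset Z$ with $(K_Y+Z)\cdot C<0$.
\end{proof}

\begin{remark}\label{muconst}
A family $F\in R[[x]]$ with a simultaneous orbifold log resolution over a complete local ring $R$ is $\mu$-constant. Indeed, the charts show that $F$ has no critical point outside $x=0$. So the complete intersection $R[[x]]/\Jac(F)$ is finite, free and supported on $x=0$.
\end{remark}

\begin{prop}\label{formal}
The stratum $K$ is smooth at every $g$. Each model of $g$ as in Lemma \ref{type} extends to a family of good models over $\hat\cO_{K,g}$.
\end{prop}

\begin{proof}
For an Artin ring $R$, consider the following data: a locally trivial deformation of $(Y,\Delta)$; a lift of $\pi$ to a morphism to $\Spec R[[x]]$ which sends $\cE$ to $x=0$; and a lift $F\in R[[x]]$ of $g$ whose divisor is the deformation of $\dv g$. Since $H^1(\cO_Y)=H^1(\cO_Y(-E))=0$, the last two can always be lifted along with the first. By Proposition \ref{vanish}, these data therefore form a smooth functor $\mathcal F$.

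Two liftings along a small extension with the same $F$ agree outside $E$. So they differ by an element of $H^1_E(\Theta_Y(-\log\Delta))=0$. Thus $F$ determines the data, and the tangent space of $\mathcal F$ is a subspace $W\subset\m$. It contains $\m\Jac(g)\supset\m^{\nu+1}$.

Choose $F\in\mathcal F(R)$ over a power series ring $R$ whose first-order terms form a basis of $W/\m^{\nu+1}$. By Grothendieck's existence theorem it comes from a family of good models, so it is $\mu$-constant. By Remark \ref{det} we may truncate it in degree $\nu$. It then defines a surjection $\hat\cO_{K,g}\to R$.

By induction on small extensions, every element of $\mathcal F$ of degree $\le\nu$ is induced from $F$. So, by Proposition \ref{persist}(1), the kernel of the surjection vanishes on every branch of every curve in $K$ through $g$. As $K$ is reduced, the kernel is zero.
\end{proof}

\section{Rational Parametrization of the $\mu$-constant Stratum}\label{rat}

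We identify the rays of $\mathbb R^3_{\ge0}$ with the points of the triangle $e_1e_2e_3$. Let $\Sigma$ be a rational triangulation which has inner vertices and no further vertices on the boundary, and let $Y\to\A^3$ be its toric orbifold. Its Cox coordinates are $s_w$, for the inner vertices $w$, and $y_1,y_2,y_3$. They define divisors $E_w$ and $D_k$, and $x_k=y_k\prod_w s_w^{w_k}$. Put $\cL_k=\cO(D_k)=\cO(-\sum_w w_kE_w)$. The fields $\partial/\partial y_k$ give
\begin{equation}\label{split}
\Theta_Y(-\log E)\cong\cL_1\oplus\cL_2\oplus\cL_3 .
\end{equation}

\begin{defn}
Let $A$ and $B$ denote local rings of smooth complex varieties at closed points. A \textbf{family of type $\Sigma$} over $B$ is a proper modification $\cY\to\A^3_B$ of algebraic spaces, isomorphic outside $x=0$, with closed fiber $Y$ and exceptional divisors $\cE_w$ lifting the $E_w$, which is \'etale locally the product of $(Y,E)$ with $\Spec B$.

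We call $\Sigma$ \textbf{parametrizable} if every such family is induced, by a surjection $A\to B$, from a family for which $\Frac A$ is rational over $\C$ and each $\cE_w$ is rational over $\Frac A$.
\end{defn}

If $\Sigma$ has one inner vertex $w$, it is parametrizable. Indeed, the $\cL_k$ are nef, so they have no higher cohomology and the $y_k$ lift to $\cY$. The lifts give coordinates in $B[x]$ in which $\cY$ is the weighted blow-up with weights $w$. We lift their coefficients to a local ring of an affine space. The general case will be reduced to this one.

\subsection*{Cuts}
Let $\cD$ be the union of the simplices of $\Sigma$ which contain no $e_k$. It is bounded by three paths $L_k$, where $L_k$ is the part of the link of $e_k$ lying in $\cD$. The paths may touch, overlap or be points. The paths $L_i$ and $L_j$ have a common endpoint, the \textbf{corner} $w^{ij}$.

All of the following notions are used for every permutation of the indices. In the chart $w_3=1$, the path $L_1$ is a graph $w_1=\psi(w_2)$, running from $w^{13}$ to $w^{12}$. A break point is a \textbf{peak} if $\psi$ is concave there, and a \textbf{valley} otherwise. Put $\lambda=(w_1+w_2)/w_3$. The corner $w^{12}$ is \textbf{blocked} by $L_1$ if $\lambda$ strictly decreases along the last segment of $L_1$.

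We shrink $\cD$ by two operations.
\begin{itemize}
\item A \textbf{side cut} removes a convex polygon bounded by an arc of $L_1$ and its chord $[u',u'']$. The chord replaces the arc. Let $\sigma$ be the convex hull of $e_1,u',u''$.
\item A \textbf{corner cut} removes a triangle $u'w^{12}u''$, possibly degenerate. Here $[u',w^{12}]\subset L_1$, $[u'',w^{12}]\subset L_2$, and $\lambda(u')=\lambda(u'')\le\lambda(w^{12})$. Some point $v$ of the chord $[u',u'']$ becomes the new corner, and $L_1$ and $L_2$ now end with $[u',v]$ and $[u'',v]$. Let $\sigma$ be the convex hull of $e_1,e_2,u',u''$.
\end{itemize}
We subdivide $\cD$ so that each chord is a point or a union of at least two edges, and join $L_k$ to $e_k$. Then a cut changes the triangulation only inside $\sigma$. Let $Y_\sigma\subset Y$ be the open set given by the simplices in $\sigma$.

\begin{lemma}\label{rigid}
Both before and after a cut, $H^1(Y_\sigma,\cL_k)=0$ for all $k$.
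\end{lemma}

\begin{proof}
By \cite[Theorem 9.1.3]{CLS}, we must show for each $b\in\mathbb Z^3$ that the vertices $w\in\sigma$ with $\langle b,w\rangle<0$ span a connected or empty subcomplex, where $e_k$ is omitted if $b_k=-1$. If nothing is omitted, this follows from the convexity of $\sigma$. Otherwise it suffices that the negative vertices on the link of $e_k$ in $\sigma$ form an interval. This is clear when the link has no valley, which settles side cuts.

For a corner cut and $k=1$, the link runs straight from $u'$ to the corner $w$, and then to $e_2$. The only possible failure is that $b$ is negative at $u'$ and $e_2$ but not at $w$. Then $b_1=-1$ and $b_2\le-1$. So in the chart $w_3=1$ the function $b$ equals $b_3-\lambda-(|b_2|-1)w_2$. It does not increase from $u'$ to $w$, a contradiction.
\end{proof}

\begin{lemma}\label{cuts}
If $Y\to\A^3$ is projective, finitely many cuts reduce $\cD$ to a point.
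\end{lemma}

\begin{proof}
In this proof, the vertices of a path are its ends and break points. We keep the following invariant:
\begin{itemize}
\item[$(*)$] Each valley of $L_k$, and each corner blocked by $L_k$, lies on the initial path $L_k$.
\end{itemize}
Indeed, a cut creates no valley and blocks no existing corner. A new corner $v$ can be blocked by $L_1$ only if $v=u'$, and then $u'$ was a valley.

(a) Suppose that a peak of $L_k$ lies on no other path. Let $\tau$ be the triangle spanned by the peak and its two neighbors. Let $H$ be the convex hull of these neighbors and of the vertices of the other paths in $\tau$. Then $\tau\setminus H\subset\cD$. We remove it by side cuts along the lines supporting the edges of $H$.

(b) Suppose that two paths share a final segment. We remove it, up to the nearest vertex, by a corner cut with $u'=u''$.

Suppose now that neither (a) nor (b) applies. Then $L_1$ and $L_2$ meet only in $w^{12}$. Otherwise their final arcs would bound a simple polygon, and one of its at least three convex vertices would be a peak as in (a). Hence $\cD$ is either a point, or a simple polygon whose three paths have no peaks.

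(c) In the second case some corner is not blocked. To see this, let $\varphi$ be the piecewise linear function on the initial fan with $\varphi(e_k)=0$ and $\varphi(w)=n_w$. It is concave and non-negative, hence non-decreasing in each coordinate. For $w$ on the initial $L_k$ and $c\geq0$, we have $\varphi(w+ce_k)=\varphi(w)$.

Suppose that $w=w^{12}$ is blocked by $L_1$. Put $w'=w^{13}$ and normalize $w_3=w'_3=1$. Since $\psi$ is convex, $\lambda$ decreases along all of $L_1$. So $|w|<|w'|$, where $|\cdot|$ is the sum of the coordinates. Also $w'_2<w_2$, so $(*)$ gives $\varphi(w')\le\varphi(w+ce_1)=\varphi(w)$ for large $c$. Therefore a corner at which $|w|/\varphi(w)$ is maximal is not blocked. Say it is $w^{12}$.

If $\lambda$ is constant on one of its two segments, a degenerate corner cut moves the corner to the other end of that segment. Otherwise, lower a level line of $\lambda$ until the triangle it cuts off first contains another vertex $v$, and cut with new corner $v$. An end of the chord which was not a vertex, or which was the old corner, is now a peak on no other path. We remove it at once by (a).

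After each of the steps (a), (b), (c), the set $\cD$ is strictly smaller, and all vertices belong to the initial finite set of vertices. So the process ends.
\end{proof}

\begin{lemma}\label{surgery}
If $\Sigma$ arises from $\Sigma'$ by a cut and $\Sigma$ is parametrizable, then so is $\Sigma'$.
\end{lemma}

\begin{proof}
Let $C\subset Y_\sigma$ and $C'\subset Y'_\sigma$ be the reduced fibers over the fixed point of the affine toric variety of $\sigma$. Then $Y\setminus C=Y'\setminus C'$.

Let $\cY$ be a family of type $\Sigma$ over $B$. By \eqref{split} and Lemma \ref{rigid}, the formal deformation of $(Y_\sigma,E)$ over $\hat B$ is trivial. Call a closed subspace $\cC\subset\cE$ a \textbf{center} if it is the constant deformation of $C$ in some such trivialization. A \textbf{frame} is an isomorphism of the completion of $(\cY,\cE)$ along $\cC$ with that of $(Y_\sigma,E)_B$ along $C_B$, which is the identity on the closed fiber. We use the same terms for $\Sigma'$.

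By Artin's theorems on formal dilatations and contractions (\cite[Theorems 3.1 and 3.2]{Ar}; see \cite{CdJ} for the base), we can replace the completion along $C_B$ by that along $C'_B$, passing through a common toric refinement. So framed families of types $\Sigma$ and $\Sigma'$ correspond to each other, compatibly with base change.

\emph{Frames lift along a surjection $A\to B$, once the family and the center are lifted.} Let $\cC_k$ be the union of the components of $\cC$ whose closed fiber lies in $D_k$. By the Cox description of $Y_\sigma$, a frame is the same as three formal sections of the sheaves $\mathcal G_k=I_{\cC_k}\cL_k$ which lift the $y_k$.

The finite $A$-modules $H^0(\mathcal G_k/I_\cC^j\mathcal G_k)$ form an inverse system. Over $\hat A$ it is obtained from the system of the closed fiber by extension of scalars. By faithful flatness, it satisfies the Mittag-Leffler condition, and its stable images are free and commute with base change. So the map on inverse limits is surjective. The case $B=\C$ shows that frames exist.

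\emph{Centers for $\Sigma$ lift, after possibly enlarging $A$.} Suppose first that the chord is not a point. Then $C$ is the union of one or two chains of curves $C_k=D_k\cap E^{(k)}$. Here $E^{(k)}$ is the union of the $E_u$, for the inner vertices $u$ of the link of $e_k$ in $\sigma$.

The dual complex of $E^{(k)}$ is a path, so $\cO_{E^{(k)}}$ has no higher cohomology. By Lemma \ref{rigid}, $H^1(C_k,\cL_k)=0$. Hence $\cL_k|_{E^{(k)}}$ has no higher cohomology. So the flat deformations of $C_k$ in $\cE^{(k)}$ are cut out by the lifts of $y_k|_{E^{(k)}}$, and they lift from $B$ to $A$.

All of them give centers, because $H^0(Y_\sigma,\cL_k)\to H^0(C_k,\cL_k)$ is surjective. Indeed, $\cL_k$ has degree $0$ on each component of $C_k$, except that the degree is negative on the component belonging to a corner. So $H^0(C_k,\cL_k)=0$ for a corner cut. For a side cut, a non-zero section is a multiple of $y_kx^b$, where $b_k=-1$ and $b$ vanishes on the chord. Such a section extends to $Y_\sigma$.

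Suppose next that the chord is a point $u$. Then $C$ is the point $D_1\cap D_2\cap E_u$. A center is a section through $C$ of the locus $\mathcal Z\subset\cE_u$ fixed by the stabilizer of $C$. The space $\mathcal Z$ is projective over $A$ and smooth near $C$. It is a section, or a conic bundle with a section cut out by a lift of $y_1$ or $y_2$, or all of $\cE_u$. In each case it is rational over $\Frac A$. We replace $A$ by $\cO_{\mathcal Z,C}$, which maps onto $B$ by means of the given center. The diagonal is the required lift.

Now let a family of type $\Sigma'$ over $B$ be given. It has a center: either $C'$ is a union of components $E_w$, or the cut only moves the corner along the chord and the argument for chains applies. Choose a frame and pass to type $\Sigma$. Lift the family to a ring $A$ as in the definition, then lift the center and the frame, and return to type $\Sigma'$. The new exceptional divisors are constant toric varieties over $A$, and the others change only birationally.
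\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Smoothness is Proposition \ref{formal}. Let $L'$ be the smallest extension of $\C(K)$ over which all lc places of the geometric generic germ are defined. It is finite and Galois. In a family of good models over $\hat\cO_{K,g}$, all strata have geometrically connected fibers. So $L'$ embeds into $\Frac\hat\cO_{K,g}$ for every $g$. Hence the normalization of $K$ in $L'$, or in any intermediate field, is finite and \'etale over $K$.

Let $Y$ be the toric model of Proposition \ref{toric}. We may take $f$ to be a polynomial, and $\nu$ as large as we like. Choose $N$ sufficiently divisible and with distinct coefficients. The family over $\hat\cO_{K,f}$ is the blow-up of the ideal $\mathfrak a=\pi_*\cO(-N)$, whose quotient is free of finite rank. Thus $\mathfrak a$ is a point of a Grassmannian $\mathrm{Gr}$. It is defined by lc places, so its coordinates generate a subextension $L$ of $L'$.

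Let $\tilde K$ be the normalization of $K$ in $L$. It is birational to the closure $\Gamma\subset K\times\mathrm{Gr}$ of the point given by the generic germ and $\mathfrak a$. Let $B=L\cap\hat\cO_{K,f}$, a local ring of $\tilde K$. Then $\mathfrak a$ is defined over $B$, and its blow-up is a family over $B$ with closed fiber $Y$. Each exceptional component is defined over $B$, since the multiplicities are distinct.

Subdivide $\cD$ along the chords given by Lemma \ref{cuts}, and make the corresponding toroidal modification of the family. This is crepant, keeps $X$ nef and preserves orbifold normal crossings. By Lemmas \ref{cuts} and \ref{surgery}, the resulting family is induced by a surjection $A\to B$ with $\Frac A$ rational.

The tautological germ over $B$ is a section of $\cO(-\sum_w\operatorname{ord}_{E_w}(f)\,\cE_w)$. On the toric closed fiber this sheaf is $\cO(X)$, which is nef and so has no higher cohomology. Hence the germ lifts to some $F_A\in A[x]$, and $F_A$ may be truncated in degree $\nu$. By Remark \ref{muconst}, $F_A$ is $\mu$-constant. In the same way, $\mathfrak a$ lifts to the ideal $\mathfrak a_A$ defined by the pull-back of $N$.

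We obtain a morphism $(F_A,\mathfrak a_A):\Spec A\to K\times\mathrm{Gr}$. The closure of its image is irreducible and contains $\Gamma$. It is generically finite over $K$, because $\mathfrak a_A$ is defined by lc places of $F_A$. So it equals $\Gamma$. Thus the birational map $\Spec B\to\Gamma$ factors through $\Spec A$. By \cite{Ba}, applied to the smooth rational variety with local ring $A$, it also factors through an open subset of an affine space. Hence $\Gamma$, and with it $\tilde K$, is retract rational.
\end{proof}

\end{document}
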